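\documentclass[12pt]{amsart}

\usepackage{amssymb,amsmath}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\newcommand{\BR}{\mathbb{R}}
\newcommand{\BD}{\mathbb{D}}
\newcommand{\e}{\varepsilon}
\newcommand{\kk}{\mathfrak{k}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\Fl}{\operatorname{Fl}}
\newcommand{\wh}{\widehat}
\newcommand{\wt}{\widetilde}
\newcommand{\step}[1]{\medskip\noindent{\bf #1}}

\begin{document}

\title[Curves which bound $H$-surfaces]{Flux is the only obstruction\\ to the generic $H$-Plateau Problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine, up to closure, the set of smooth Jordan curves in $\BR^3$ which bound a compact immersed surface of constant mean curvature $H$. It is the set of curves which satisfy the classical flux inequalities. In particular, for a generic Jordan curve, the upper bound on $H$ given by the flux formula is sharp, and a dense set of smaller values of $H$ are each attained by infinitely many surfaces. No smallness or convexity condition is imposed on the curve.
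\end{abstract}

\maketitle

\section{Introduction}

The $H$-Plateau problem asks whether a given Jordan curve $\Gamma\subset\BR^3$ bounds a compact surface of a given constant mean curvature $H>0$. The classical answers are sufficient conditions. There is a solution if $\Gamma$ lies in a ball of radius $1/H$ \cite{Hi}, if it lies in a cylinder of radius $1/(2H)$ \cite{GS}, or if it spans a surface of area less than $2\pi/(3H^2)$ \cite{We, St}. Coskunuzer's work on embedded solutions \cite{Co} likewise places the curve on the boundary of a sufficiently mean convex domain. In each case the hypothesis serves to keep a minimizing sequence under control.

In the other direction there is a necessary condition, found by Heinz \cite{He} for translations and contained in general in the balancing formula of \cite{KKS}. Let $\kk$ be the $6$-dimensional space of Killing fields of $\BR^3$. For $Z\in\kk$, let $\omega_Z$ be a $1$-form with $d\omega_Z=\det(Z,\cdot,\cdot)$, so that $\int_\Gamma\omega_Z$ is the flow of $Z$ through $\Gamma$. Let $T$ be the unit tangent of $\Gamma$. If $\Gamma$ bounds an $H$-surface, then
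\begin{equation}\label{heinz}
2H\Big|\int_\Gamma\omega_Z\Big|\ \leq\ \int_\Gamma|Z\times T|\qquad\mbox{for all } Z\in\kk .
\end{equation}
We write $H^*(\Gamma)\leq\infty$ for the supremum of the values of $H$ which satisfy \eqref{heinz}. For a round circle, the spherical caps attain all these values. For other curves, $H^*(\Gamma)$ can be arbitrarily large compared with the bounds in the existence theorems. The problem of finding the true range of $H$ is recorded as open, even for planar curves, in \cite[Section 3]{Lo}.

In this paper, we show that generically there is no obstruction other than \eqref{heinz}. By an {\em $H$-surface} we mean a compact, connected, oriented surface which is smoothly immersed up to its boundary and has constant mean curvature $H$. Jordan curves are smooth and oriented, and the space of such curves carries the $C^\infty$ topology. Let $\U_H$ be the open set of curves for which \eqref{heinz} is strict for every $Z\neq0$.

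\begin{thm}\label{main1}
Let $H>0$. A Jordan curve in $\BR^3$ is a limit of Jordan curves which bound $H$-surfaces if and only if it satisfies \eqref{heinz}. Moreover, for every $g$, there is an open dense subset of $\U_H$ in which every curve bounds an $H$-surface of genus at least $g$.
\end{thm}

Rellich's conjecture, proved in \cite{BC, Str}, provides two solutions when $H$ is small. Once the genus is left free, Theorem \ref{main1} provides infinitely many, all the way up to the flux bound. Below, {\em generic} refers to a countable intersection of open dense sets.

\begin{cor}\label{generic}
For a generic Jordan curve $\Gamma$, the set of all $H>0$ such that $\Gamma$ bounds an $H$-surface is contained in $(0,H^*(\Gamma)]$, and it contains an open dense subset of this interval. For every rational $H\in(0,H^*(\Gamma))$, such a curve bounds $H$-surfaces of arbitrarily large genus.
\end{cor}

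We stress two limitations. The surfaces we construct are not embedded. Also, the proof needs an arbitrarily small perturbation of the curve, so it does not decide the problem for an individual curve given in advance (see Section \ref{remarks}).

The closest earlier result is due to Kapouleas \cite{K2}, who showed that a round circle of radius less than $1/H$ bounds $H$-surfaces of every genus $g\geq3$. From \cite{K1, K2} we take the idea of modeling a surface on a balanced graph of spheres and Delaunay pieces, and of closing it up by using very long pieces. Our treatment of a single Delaunay end follows \cite{MP, MPP}. The linear theory on surfaces with such ends goes back to \cite{KMP}, and end-to-end gluing was used to produce compact surfaces in \cite{JP}. Large arrays of small necks appear in doubling constructions \cite{BP, KY}. In those works the necks are attached to spheres or to other special surfaces. Here we start from an arbitrary surface, whose mean curvature need not be close to $H$.

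\vspace{.2cm}

\noindent {\em Outline of the proof:} The strict flux inequalities give an immersed disk bounded by $\Gamma$ whose boundary flux is almost zero. We regard the error in its mean curvature as a distribution of normal forces, and we supply these forces by attaching a large number of thin Delaunay ends. The result is a noncompact surface $B$ with boundary $\Gamma$ and mean curvature exactly $H$, whose ends exert no total force or torque. Hence the ends can be tied to a large framework of spheres and Delaunay pieces which is in equilibrium. To solve the closing conditions exactly, we must be able to move the ends of $B$ independently. By unique continuation, small changes of $\Gamma$ allow this.

The paper is organized as follows. Section 2 collects the facts we need on flux and on Delaunay surfaces. In Section 3, we attach Delaunay ends to a disk and to a sphere. In Section 4, we close up the ends and prove the results above. Section 5 contains some final remarks.

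\section{Preliminaries}

An oriented immersed surface has unit normal $N$, and its mean curvature $h$ is defined by $\Delta x=2hN$. Thus the unit sphere with its inward normal has $h=1$. Along the boundary, $\nu=T\times N$ is the outward conormal.

\subsection{Flux}

The {\em flux} of a boundary curve $\gamma$ is the element of $\kk^*$ given by
$$\Fl(\gamma)(Z)=\int_\gamma\langle Z,\nu\rangle-2H\int_\gamma\omega_Z .$$
Its restrictions to the translations and to the rotations about the origin are identified with two vectors, the {\em force} and the {\em torque}. A Killing field has zero divergence along every surface. Hence, on any compact oriented immersed surface $\Sigma$, the divergence theorem and Stokes' theorem give
\begin{equation}\label{flux}
\Fl(\partial\Sigma)(Z)=2\int_\Sigma(h-H)\langle Z,N\rangle .
\end{equation}
As $|\langle Z,\nu\rangle|\leq|Z\times T|$, this proves that \eqref{heinz} is necessary. From now until Section \ref{conseq}, we rescale so that $H=1$. We also fix a Euclidean norm on $\kk^*$, and we denote the closed unit disk by $\BD$.

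\begin{lem}\label{disks}
Let $\Gamma\in\U_1$. There are $\kappa>0$ and conformal immersions $\iota_\sigma:\BD\to\BR^3$ with boundary $\Gamma$, depending continuously in $C^\infty$ on $\sigma\in\kk^*$, $|\sigma|\leq\kappa$, such that the boundary flux of $\iota_\sigma$ is within $\kappa/2$ of $\sigma$. All these disks contain a common open piece of positive Gauss curvature.
\end{lem}

\begin{proof}
To a smooth normal field $b$ along $\Gamma$, assign the functional $Z\mapsto\int_\Gamma\langle Z,b\rangle$. This linear map is onto $\kk^*$, because no $Z\neq0$ is everywhere tangent to $\Gamma$. So the image of $\{\sup|b|<1\}$ is an open convex set. Its support function is $\int_\Gamma|Z\times T|$. By the strict inequalities and the separation theorem, it contains the functional $Z\mapsto2\int_\Gamma\omega_Z$. Thus, for small $\kappa$, there are normal fields $b_\sigma$, affine in $\sigma$, with $|b_\sigma|<1$ and
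$$\int_\Gamma\langle Z,b_\sigma\rangle-2\int_\Gamma\omega_Z=\sigma(Z).$$
Parametrize $\Gamma$ by $t\in\BR/2\pi\mathbb{Z}$, identify its normal planes with $\mathbb{C}$ by an orthonormal frame, and put
$$\nu_\sigma=\frac{e^{int}+b_\sigma}{1+\overline{b_\sigma}\,e^{int}} .$$
This is a unit normal field. Expanding in powers of $e^{int}$, we see that $\nu_\sigma\to b_\sigma$ weakly as $n\to\infty$, uniformly in $\sigma$. So, for large $n$, any surface with conormal $\nu_\sigma$ has the required flux.

By Smale's covering homotopy theorem \cite{Sm}, a closed curve with a conormal field bounds an immersed disk if its loop of frames $(T,\nu,T\times\nu)$ has the same class in $\pi_1(SO(3))=\mathbb{Z}_2$ as for the round disk. Replacing $n$ by $n+1$ changes this class. Hence we can choose $n$ so that $\nu_0$ is the conormal of an immersed disk. We modify this disk near an interior point to create a piece of positive curvature. To get $\iota_\sigma$, we twist a thin boundary collar around $\Gamma$ through the angle from $\nu_0$ to $\nu_\sigma$, cutting off the angle away from $\Gamma$. Finally, we pass to the normalized conformal parametrizations.
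\end{proof}

\subsection{Delaunay ends}

Let $0<|\tau|\leq\frac1{40}$. The Delaunay surface of weight $\tau$ is parametrized by $(\varrho(s)e^{i\theta},\zeta(s))$, where $\varrho>0$ is periodic and nonconstant, and
$$(\varrho')^2=\varrho^2-(\varrho^2+\tau)^2,\qquad \zeta'=\varrho^2+\tau .$$
It is an unduloid if $\tau>0$ and a nodoid if $\tau<0$. Its metric is $\varrho^2(ds^2+d\theta^2)$. For the normal $N=\varrho^{-1}(-\zeta'e^{i\theta},\varrho')$, its principal curvatures are $1\pm\tau/\varrho^2$. The circles where $\varrho$ is minimal are the {\em necks}, and the surface is symmetric in the plane of each neck. Integrating the equations, one finds that consecutive necks are at distance
$$\Pi(\tau)=\begin{cases}\displaystyle 2\int_0^{\pi/2}\sqrt{\sin^2t+4\tau\cos^2t}\ dt, & \tau>0,\\[3mm] \displaystyle 2\int_0^{\pi/2}\frac{\sin^2t}{\sqrt{\sin^2t-4\tau}}\ dt, & \tau<0 .\end{cases}$$
So $\Pi$ is real analytic for $\tau\neq0$, and
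\begin{equation}\label{period}
\Pi(\tau)\to2,\qquad \Pi'(\tau)=(2+o(1))\log(1/|\tau|)\qquad\mbox{as }\tau\to0 .
\end{equation}

Throughout the construction, $\e>0$ is a small parameter, and
\begin{equation}\label{scales}
r=\e^{2/3},\qquad \eta=\e^{1/3},\qquad \e/C_0\leq|\tau|\leq C_0\e ,
\end{equation}
where $C_0$ does not depend on $\e$. Notice that $\e/r=\eta$ and $\e\eta=r^2$. We normalize by $\varrho(0)=r$, $\varrho'(0)<0$ and $\zeta(0)=0$. The {\em Delaunay end} $D(\tau,a,Y)$ is the part $s\geq0$, moved rigidly so that the positive $\zeta$-direction is the unit vector $a$ and the first neck is centered at $Y$. With the conormal pointing towards infinity, each of its circles has flux
\begin{equation}\label{endflux}
Z\mapsto2\pi\tau\langle Z(Y),a\rangle .
\end{equation}

If $h(w)$ is the mean curvature of the normal graph of a function $w$ over the end, we write
$$M(w)=2\varrho^2(h(w)-1)=\LL w+\Q(w),\qquad \LL=\partial_s^2+\partial_\theta^2+q,$$
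where $q=2\varrho^2+2\tau^2/\varrho^2$. Since $|\varrho+\tau/\varrho|\leq1$, we have $0<q\leq2-4\tau\leq2.1$. Also, $|(\log\varrho)'|\leq1$ and $(\log\varrho)''=\tau^2/\varrho^2-\varrho^2$. Therefore the bands $[s,s+1]\times S^1$, dilated by $1/\varrho(s)$, have uniformly bounded geometry. It follows that, on each band,
\begin{equation}\label{quad}
|\Q(w_1)-\Q(w_2)|_{0,\alpha}\leq C\varrho^{-1}\big(|w_1|_{2,\alpha}+|w_2|_{2,\alpha}\big)|w_1-w_2|_{2,\alpha}
\end{equation}
whenever $|w_j|_{2,\alpha}\leq\varrho/C$, with $C$ independent of $\tau$. Here $\alpha\in(0,1)$ is fixed.

Let $\|w\|_{k,\alpha;\mu}$ be the supremum over $s$ of $e^{\mu s}$ times the $C^{k,\alpha}$ norm of $w$ on $[s,s+1]\times S^1$, and let $C^{k,\alpha}_\mu$ be the corresponding space. The {\em high part} of a function of $\theta$ is the sum of its Fourier modes of order $|j|\geq2$. From now on, $\mu=5/4$.

\begin{lem}\label{linear}
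Let $g\in C^{0,\alpha}_\mu$, and let $\varphi\in C^{2,\alpha}(S^1)$ be equal to its high part. There is exactly one $w\in C^{2,\alpha}_\mu$ such that $\LL w=g$ and the high part of $w(0,\cdot)$ is $\varphi$. It satisfies $\|w\|_{2,\alpha;\mu}\leq C(\|g\|_{0,\alpha;\mu}+|\varphi|_{2,\alpha})$, with $C$ independent of $\tau$. The same holds on any half cylinder $s\geq s_0$. For $\varphi=0$, the solution operator is also bounded from $e^{-\mu s}L^2$ to $e^{-\mu s}W^{2,2}$.
\end{lem}

\begin{proof}
A mode of order $|j|\leq1$ solves $w_j''=(j^2-q)w_j+g_j$, where $|1+j^2-q|\leq2$. For a real solution $y$ of the homogeneous equation, this gives $|(y^2+y'^2)'|\leq2(y^2+y'^2)$. So the fundamental matrix from $s'$ to $s$ has norm at most $e^{|s-s'|}$. As $\mu>1$, integration from $s=\infty$ gives the unique decaying solution, with a uniform bound.

On the high modes $-\LL$ is coercive. Solve the Dirichlet problem on a long finite cylinder, with zero data at the far end. The $L^2(S^1)$ norm $y(s)$ of the solution satisfies $y''\geq1.9\,y-\|g(s,\cdot)\|_{L^2}$ weakly. With $\mu'=\sqrt{1.9}>\mu$, the maximum principle gives
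$$y(s)\leq e^{-\mu's}\|\varphi\|_{L^2}+\int_0^\infty e^{-\mu'|s-s'|}\|g(s',\cdot)\|_{L^2}\,ds' .$$
Now let the length of the cylinder go to infinity. Uniqueness follows from the same differential inequality. Local elliptic estimates finish the proof in both scales of spaces.
\end{proof}

\subsection{A convention on fixed points}\label{topology}

We will use the Schauder--Tychonoff theorem: a continuous map of a nonempty compact convex subset of a locally convex space into itself has a fixed point. For this purpose, closed balls in H\"older spaces are given the topology of local uniform convergence, in which they are compact. All our maps are built from explicit formulas and from solutions of elliptic problems which are unique in such a ball. By the Arzel\`a--Ascoli theorem and this uniqueness, they are continuous.

\section{Attaching Delaunay ends}

In this section, we attach many ends to the disks $\iota_\sigma$, and a bounded number of ends to a round sphere. The constants here are independent of $\e$ and $\sigma$, and $\e$ is always assumed to be sufficiently small.

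\subsection{One end}

Let $\iota$ be one of the immersions $\iota_\sigma$, or the inclusion of the unit sphere. Let $z$ be a conformal coordinate centered at a marked point, isometric at $z=0$, and defined for $|z|\leq r$. On $\BD$ we use an affine function of the standard coordinate, and on the sphere we use stereographic projection. The {\em matching data} are a number $c$, a vector $b\in\BR^2$, and a function $\varphi$ on $S^1$ equal to its high part, with
\begin{equation}\label{data}
|c|\leq\eta,\qquad|b|\leq\eta,\qquad|\varphi|_{2,\alpha}\leq\e^{5/4}.
\end{equation}
Let $w_0$ be the harmonic function on $|z|\leq r$ with boundary values $\varphi$, and put $P=c+b\cdot z+w_0$.

Define $\Theta(z,t)=\iota(z)+(c+b\cdot z+t)N(z)$ and $X=\Theta(0,0)$. Let $n$ be the unit normal of the surface $\Theta(\cdot,0)$ at $X$. Let $J:\BR^2\to n^\perp$ be the isometric factor in the polar decomposition of $d_z\Theta(0,0)$. We place the Delaunay end of weight $\tau$ as
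\begin{equation}\label{place}
(s,\theta)\mapsto X+J(\varrho e^{i\theta})-\zeta n .
\end{equation}
So its direction is $a=-n=-N(0)+O(\eta)$. For later use, we allow a {\em forcing term}. This is a function $g$ on the end, supported in $s\geq11$, with $\|g\|_{0,\alpha;\mu}\leq\e^2$.

\begin{lem}\label{end}
Let $\tau$ satisfy \eqref{scales}, let $(c,b,\varphi)$ satisfy \eqref{data}, and let $g$ be a forcing term. There is an immersed half cylinder, depending continuously on these data and on $\iota$, with the following properties.
\begin{itemize}
\item For $s\geq3$, it is the normal graph over \eqref{place} of a function $w$ with $M(w)=g$ and $\|w\|_{2,\alpha;\mu}\leq C\e^{5/4}$. For $s\leq 11$, it has $h=1$.
\item For $0\leq s\leq\log4$, it is the normal graph over the annulus $r/4\leq|z|\leq r$ of $\iota$ of a function
$$U=\tau\log(|z|/r)+P+V ,$$
where $V$ has $C^{2,\alpha}$ norm at most $Cr^2$ in the variable $z/r$.
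\end{itemize}
\end{lem}

\begin{proof}
For $0\leq s\leq3$ and $|w|\leq r$, we compare two maps of $(s,\theta,w)$. The first is $\Theta(re^{-s+i\theta},-\tau s+w)$. The second moves the point \eqref{place} a distance $w$ along its normal. Write points of $\BR^3$ as $X+Jy+tn$. In this range, $\varrho=re^{-s}(1+O(\eta^2))$ and $\zeta=\tau s+O(r^2)$. Hence, by Taylor expansion, both maps have the form
\begin{equation}\label{form}
y=re^{-s+i\theta}+O(\eta r),\qquad t=-\tau s+(1+O(\eta))w+O(r^2).
\end{equation}
The error terms obey the same bounds after applying $\partial_s$, $\partial_\theta$ and $r\partial_w$. Using a fixed cutoff function of $s$, let $\Xi$ be a map which equals the first one for $s\leq2$ and the second one for all $s\geq3$. It also has the form \eqref{form} for $s\leq3$.

For the surface $\Xi(s,\theta,w(s,\theta))$, write
$$2\varrho^2(h-1)=\LL w+\Q(w)+\E(w).$$
The term $\E(w)$ is supported in $s\leq3$. When $w=0$, this part of the surface is a graph $t=\tau\log(|y|/r)+O(r^2)$. The logarithm is harmonic, so the mean curvature is $O(1+\eta^3/r)=O(1)$, and $|\E(0)|_{0,\alpha}\leq Cr^2$. After dilation by $1/r$, the map $\Xi$ and the second map are $O(\eta)$-close with all derivatives. So $\E$ has Lipschitz constant $O(\eta)$ on the set $|w|_{2,\alpha}\leq r/C$.

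Regard $w_0$ as a function of $(s,\theta)$ through $z=re^{-s+i\theta}$, and put $w=w_0+V$. We must solve
$$\LL V=g-qw_0-\Q(w_0+V)-\E(w_0+V),$$
and we require the high part of $V(0,\cdot)$ to vanish. From $re^{-s}\leq\varrho\leq re^s$ we get $q\leq C\min(1,\eta^2e^{2s})$. As $w_0=O(\e^{5/4}e^{-2s})$, this gives $\|qw_0\|_{0,\alpha;\mu}\leq C\e^{5/4}\eta^{3/4}=C\e^{3/2}$. By \eqref{quad} and $\mu>1$, the map $\Q$ has Lipschitz constant $O(\e^{5/4}/r)$ on the set $\|w\|_{2,\alpha;\mu}\leq C\e^{5/4}$. Thus the right hand side has norm $O(r^2)$ at $V=0$, and its Lipschitz constant is $O(\eta)$. By Lemma \ref{linear} and the contraction principle, there is a unique solution with $\|V\|_{2,\alpha;\mu}\leq Cr^2$.
\end{proof}

\subsection{Many ends}\label{many}

We treat two cases together.

\smallskip

{\bf (D)} $\Sigma=\BD$, immersed by $\iota_\sigma$. Put $d=\e^{1/2}$. Take a maximal $2d$-separated subset of the disk of radius $1-d$, and divide $\BD$ into its Voronoi cells. Each cell contains a disk of radius $d$ and has diameter at most $6d$. In each of these disks, mark two opposite points at distance $d/2$ from the center.

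\smallskip

{\bf (S)} $\Sigma$ is the unit sphere with its inward normal. There are at most $10$ marked points, at mutual distance at least $1/C_0$. Fix a bump function $\beta\geq0$, supported in a ball of definite radius which is at a definite distance from them. Let $W$ be the $3$-dimensional space of the products of $\beta$ with linear functions.

\smallskip

Let $x_i$ be the marked points, with coordinates $z_i$. Let $\rho(x)$ be the maximum of $r$ and the distance from $x$ to the nearest marked point. In case (D) distances are Euclidean, and $\rho\leq Cd$. We denote by $|\cdot|_{k,\alpha,x}$ the $C^{k,\alpha}$ norm on the ball of radius $\rho(x)/10$ about $x$ in $\Sigma$, with the variable rescaled to unit size. Put
$$\|\psi\|=\sup_x\ \e^{-1}\rho(x)^2\,|\psi|_{0,\alpha,x}.$$
The notation $A\lesssim A'$ means $A\leq C|\log\e|^CA'$.

Let $\Delta$ be the Laplace--Beltrami operator of $\Sigma$, and define $R(u)=\Delta u-2(h(u)-1)$. The normal graph of $u$ has mean curvature $1$ exactly when $\Delta u=R(u)$. We have
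\begin{equation}\label{R}
R(u)=f+A_2(x,u,\nabla u):\nabla^2u+A_0(x,u,\nabla u),
\end{equation}
where $f=2(1-h(0))$, and $A_2$, $A_0$ are smooth and vanish at $(u,\nabla u)=0$. In case (S), $f=0$ and $A_0+2u$ vanishes to second order.

Let $\chi$ be a cutoff function, with a fixed profile in $z_i/r$, which is $0$ on the disks $|z_i|\leq r/3$ and $1$ outside the disks $|z_i|\leq r/2$. Let $\Lambda_i$ be a fixed smooth radial function of $z_i/r$ which equals $\log(|z_i|/r)$ for $|z_i|\geq r/4$. Then $\Delta\Lambda_i$ extends by zero to $\Sigma$, and it has integral $2\pi$.

Let $\K$ be the compact convex set of all $(\psi,(c_i,b_i,\varphi_i)_i)$, where $\psi$ is a function on $\Sigma$ with $\|\psi\|\leq\e^{3/10}$, and the matching data satisfy \eqref{data}. To an element of $\K$, we associate weights $\tau_i$ and a function $u$ as follows.

In case (D), the two marked points of a cell $\Omega$ get the weights
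$$\pm C_1\e-\frac1{4\pi}\int_\Omega(f+\psi).$$
We have $\int_\Omega|f|\leq C\e$ and $\int_\Omega|\psi|\lesssim\e^{13/10}$. So we can fix $C_1$ such that the weights satisfy \eqref{scales} for some $C_0$. Let $u$ solve
$$\Delta u=f+\psi+\sum\tau_i\Delta\Lambda_i,\qquad u|_{\partial\BD}=0 .$$
The weights were chosen so that the right hand side has {\em integral zero on every cell}. In this case we put $f_*=f$ and $k=0$.

In case (S), the weights are prescribed, subject to \eqref{scales}. Let $k\in W$, and $u$ orthogonal to the linear functions, be the unique solution of
$$\Delta u+2u=k+\psi+\sum\tau_i\Delta\Lambda_i .$$
In this case we put $f_*=-2u$.

Given forcing terms $g_i$, Lemma \ref{end} now provides ends and functions $U_i$, $P_i$, $V_i$. Put $\wh u=u+\sum(1-\chi)V_i$ outside the disks $|z_i|<r/4$, and define
$$\psi'=\chi R(\wh u)-f_*+\sum\big(\Delta(\chi V_i)-\chi\Delta V_i\big).$$
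The $i$-th term of the sum is supported in $r/3\leq|z_i|\leq r/2$, and it is extended by zero. Define $(c_i',b_i',\varphi_i')$ by the Fourier decomposition
$$u-V_i=c_i'+b_i'\cdot z_i+\varphi_i'\qquad\mbox{on }|z_i|=r .$$
We denote by $\T$ the continuous map which sends the given element of $\K$ to $(\psi',(c_i',b_i',\varphi_i')_i)$.

\begin{lem}\label{selfmap}
We have $\|\psi'\|\lesssim\e^{1/3}$, $|c_i'|+|b_i'|\lesssim\e^{1/2}$ and $|\varphi_i'|_{2,\alpha}\lesssim\e^{13/10}$. In particular, $\T(\K)\subset\K$. At a fixed point of $\T$, the graph of $u$ over the complement of the disks $|z_i|<r/2$ joins with the ends to form a $C^{2,\alpha}$ immersed surface, and $2(h-1)=k$ on this graph.
\end{lem}

\begin{proof}
{\bf Step 1 - Size of $u$:} We claim that
\begin{equation}\label{ubound}
|\nabla u|_{1,\alpha,x}\lesssim\frac{\e}{\rho(x)},\qquad |u|\lesssim\e^{1/2}\ \mbox{ in (D)},\qquad|u|\lesssim\e\ \mbox{ in (S)}.
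\end{equation}
In case (D), the source $\Delta u$ is bounded by $C\e/\rho^2$. So its $L^1$ norm on a cell is $\lesssim\e$. The Green function of $\BD$ satisfies $|\nabla_xG|\leq C|x-y|^{-1}$ and $|\nabla_x\nabla_yG|\leq C|x-y|^{-2}$. By the first bound, the cells within distance $20d$ of $x$ contribute $\lesssim\e/\rho(x)$ to $|\nabla u(x)|$. By the second bound and the vanishing of the integral, a cell at distance about $jd$ contributes $\lesssim\e d/(jd)^2$. There are $O(j)$ such cells, so together the remaining cells contribute $\lesssim\e/d$. This bounds $|\nabla u|$. Integration along a radius from $\partial\BD$ bounds $|u|$.

In case (S), we have $|k|\lesssim\e$, and the bounds on $|u|$ and $|\nabla u|$ follow directly from the logarithmic Green function of $\Delta+2$. In both cases, the rescaled Schauder estimates then give \eqref{ubound}.

\step{Step 2 - The new source:} The function $\wh u$ also satisfies \eqref{ubound}. In particular, $\wh u$ and $\nabla\wh u$ are $\lesssim\eta$. So the second order term in \eqref{R} is $\lesssim\eta\e/\rho^2$. In case (D), the term $A_0$ is $\lesssim\eta\leq C\eta\e/\rho^2$. In case (S), $A_0+2\wh u$ is $\lesssim\e^2/\rho^2$. All other terms of $\psi'$ are supported in the disks $|z_i|\leq r/2$, and they are $O(1)=O(\eta\e/r^2)$. The same bounds hold for the local H\"older norms. Hence $\|\psi'\|\lesssim\eta$.

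\step{Step 3 - The new matching data:} Take a disk about $x_i$ of radius $d/C$ in case (D), and of radius $1/C$ in case (S). On it, write $u-\tau_i\Lambda_i=v_1+v_2$, where $\Delta v_1=\psi$ and $v_1$ has zero boundary values. Then $|v_1|\lesssim\e^{13/10}$, and the same bound holds for the rescaled $C^{2,\alpha}$ norm of $v_1$ near $|z_i|=r$.

The function $v_2$ solves $\Delta v_2=f_*$. By \eqref{ubound}, its boundary values have oscillation $\lesssim\e$. The function $f_*$ is bounded in $C^1$, and in case (S) it is $\lesssim\e$. So, on the disk of half the radius, interior estimates give $|v_2|+|\nabla v_2|\lesssim\e^{1/2}$, and the rescaled $C^{0,\alpha}$ norm of $\nabla^2v_2$ is $\lesssim1$.

On the circle $|z_i|=r$ we have $\Lambda_i=0$. Hence $u-V_i$ differs there from the affine Taylor polynomial of $v_2$ by a function of $C^{2,\alpha}(S^1)$ norm $\lesssim\e^{13/10}+r^2$. The stated bounds on $c_i'$, $b_i'$, $\varphi_i'$ follow.

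\step{Step 4 - Fixed points:} At a fixed point,
$$\Delta u=\chi R(\wh u)+k+\sum\big(\tau_i\Delta\Lambda_i+\Delta(\chi V_i)-\chi\Delta V_i\big).$$
Outside the disks $|z_i|<r/2$, this says that $2(h(u)-1)=k$. On the disk $|z_i|\leq r$, put $v=u-\tau_i\Lambda_i-P_i-\chi V_i$. This function vanishes on the boundary circle. On the annulus $|z_i|\geq r/4$, we have $v=\wh u-U_i$ and $\Delta V_i=\Delta U_i=R(U_i)$. Therefore
$$\Delta v=\chi\big(R(U_i+v)-R(U_i)\big).$$
By \eqref{R} and the bounds above, $r^2|\Delta v|_{0,\alpha}\lesssim\eta\,|v|_{2,\alpha}$, where the norms are taken in the variable $z_i/r$. The Schauder estimate for the Dirichlet problem then forces $v=0$. Hence $u=U_i$ on $r/2\leq|z_i|\leq r$, and the pieces fit together.
\end{proof}

\begin{thm}\label{open}
Let $\Gamma\in\U_1$. For all small $\e$, there is a connected immersed surface $B$ of genus zero, with $h=1$ and boundary $\Gamma$, which has $m\geq1/(C\e)$ ends. For $s\geq3$, the $i$-th end is the normal graph of a function in $C^{2,\alpha}_\mu$ over an end $D(\tau_i,a_i,Y_i)$. The weights satisfy \eqref{scales}, the vectors $F_i=\tau_ia_i$ span $\BR^3$, and
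\begin{equation}\label{balance}
\sum F_i=0,\qquad\sum Y_i\times F_i=0 .
\end{equation}
\end{thm}

\begin{proof}
Use case (D) with $g_i=0$, and treat $\sigma$ as one more unknown. Extend $\T$ by sending $\sigma$ to $\sigma-\Fl(\Gamma)$, where the flux is computed on the graph of $u$ over $\iota_\sigma$. By \eqref{ubound} and Lemma \ref{disks}, this new value has norm at most $\kappa/2+o(1)$. So the extended map has a fixed point in $\K\times\{|\sigma|\leq\kappa\}$.

Lemma \ref{selfmap} gives a surface $B$ with $h=1$, which is smooth by elliptic regularity, and with $\Fl(\Gamma)=0$. Apply \eqref{flux} to larger and larger compact parts of $B$. By \eqref{endflux} and the exponential decay, we get \eqref{balance}. Finally, $a_i=-N(x_i)+O(\eta)$ and the marked points are $Cd$-dense. So the piece of positive curvature in Lemma \ref{disks} shows that the $a_i$ span $\BR^3$.
\end{proof}

\subsection{Spheres with prescribed ends}\label{nodes}

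In case (S), we will need to prescribe the directions of the ends exactly. Fix unit vectors $a_i^0$ which are separated as in (S), and let $a_i$ be unit vectors close to them. The matching data $(c_i,b_i)$ at the point $a^0_i$ produce an end whose direction is $a_i^0+O(\eta)$. Let $O_i$ be the shortest rotation taking this direction to $a_i$. We use $O_ia_i^0$ as the marked point, with the rotated coordinate. Then the end has direction $a_i$.

To keep the set $\K$ fixed, we transport $\psi$ by a diffeomorphism of the sphere which is close to the identity, agrees with $O_i$ near $a_i^0$, and depends continuously on the rotations. This changes $\|\cdot\|$ by a bounded factor, so Lemma \ref{selfmap} still applies. We call the resulting self-map of $\K$ the {\em node map}. It depends continuously on the parameters $(\tau_i,a_i,g_i)$. For every element of $\K$, the ends are graphs over Delaunay ends $D(\tau_i,a_i,Y_i)$ with $|Y_i|\leq2$.

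\section{Closing up the ends}

We now fix a surface $B$ as in Theorem \ref{open}. The constants in Lemma \ref{frame} are independent of $\e$. We take $\e$ so small that Section \ref{nodes} applies with these constants, with room to spare. All other constants in this section may depend on $\e$ and $B$.

\subsection{Moving the ends of $B$}

Here, and only here, we use the freedom to change $\Gamma$.

\begin{lem}\label{flex}
Let $I\subset\Gamma$ be an open arc, and let $\mathcal{N}$ be a neighborhood of $\Gamma$. There is $\delta>0$ with the following property. Let $(\tau_i',a_i',Y_i')$ be within $\delta$ of $(\tau_i,a_i,Y_i)$. Let $g_i$ be supported in $s\geq11$, with $\|g_i\|_{0,\alpha;1.3}\leq\delta$. Then there is an immersion of $B$, depending continuously on these data, such that:
\begin{itemize}
\item its boundary lies in $\mathcal{N}$, and agrees with $\Gamma$ outside $I$;
\item for $s\geq 9$, its $i$-th end is the normal graph over $D(\tau_i',a_i',Y_i')$ of a function $w_i$ with $M(w_i)=g_i$ and $\|w_i\|_{2,\alpha;1.2}\leq1/\delta$;
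\item everywhere else, $h=1$.
\end{itemize}
\end{lem}

\begin{proof}
Rescale the coordinate $s$ on each new Delaunay end so that $\varrho$ has the same period as on the old one. The factor is close to $1$, and this accounts for the exponents $1.2<\mu<1.3$ in the statement. For $s\geq7$, replace each end of $B$ by the graph of the same function over the new Delaunay end, and interpolate in $6\leq s\leq7$. Choose a smooth transverse vector field which equals the Delaunay normal for $s\geq7$. Displace the surface by $v$ times this field, and multiply $h-1$ by a positive weight which equals $2\varrho^2$ for $s\geq7$.

This defines a map from a neighborhood of $0$ in $C^{2,\alpha}_\mu(B)$ to $C^{0,\alpha}_\mu(B)$. The map and its derivative in $v$ depend continuously on $v$ and on the data. Let $A$ be this derivative at $B$ itself. Since $B$ has constant mean curvature, $A$ is the Jacobi operator of $B$, multiplied on both sides by nowhere vanishing functions. On the ends, the coefficients of $A-\LL$ decay exponentially. So Lemma \ref{linear} holds for $A$ on $s\geq s_0$, if $s_0$ is large.

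First consider $A$ on the weighted Sobolev spaces of Lemma \ref{linear}, with the condition $v|_\Gamma=0$. Patching the inverses on the ends with a parametrix on the compact part gives a right inverse modulo a compact operator. So the range is closed and has finite codimension. The kernel is finite dimensional, because by Lemma \ref{linear} a solution is controlled by its restriction to a compact set.

The annihilator of the range consists of Jacobi fields on $B$ which vanish on $\Gamma$. Suppose that such a field also annihilates $Av$ for every smooth compactly supported $v$ whose boundary values are supported in $I$. By Green's formula, its normal derivative vanishes on $I$. By unique continuation, the field is zero, as $B$ is connected. Hence there is a finite dimensional space $E\subset C_c^\infty(I)$ such that $A$ is onto when we allow $v|_\Gamma\in E$.

The same is true in the weighted H\"older spaces. Indeed, the inverses on the ends reduce the problem to a compactly supported right hand side. For such data, the Sobolev solution lies in $C^{2,\alpha}_\mu$ by local estimates.

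We make $A$ invertible by requiring $v$ to vanish at finitely many suitable points, and we apply the implicit function theorem. The solution is unique in a small closed ball, so it is also continuous in the sense of Section \ref{topology}. Its boundary values lie in $E$, so they are small in $C^\infty$.
\end{proof}

\subsection{The framework}

A {\em framework} is a finite graph with a point $p_v\in\BR^3$ for each vertex $v$ and a weight $\tau_e$ for each edge $e$. Distinct edges are allowed to cross or overlap in space. For $e=vv'$, put $\ell_e=|p_{v'}-p_v|$ and $a_{v,e}=(p_{v'}-p_v)/\ell_e$. The framework is {\em balanced} if $\sum_{e\ni v}\tau_ea_{v,e}=0$ at every vertex. It is {\em infinitesimally rigid} if every variation of the points which preserves all $\ell_e$ to first order comes from a Killing field.

By duality, on an infinitesimally rigid framework, any system of forces at the vertices with zero sum and zero moment can be written as $\big(\sum_{e\ni v}\tau_ea_{v,e}\big)_v$ for suitable weights. A complete graph on points which affinely span $\BR^3$ is infinitesimally rigid.

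\begin{lem}\label{frame}
There is a balanced, infinitesimally rigid framework with a vertex $o$ at the origin, such that the edges at $o$ have the directions $a_i$ and the weights $\tau_i$, $1\leq i\leq m$. The graph stays connected when $o$ is removed. At every other vertex there are at most $10$ edges, and the angles between them are at least $1/C$. All weights satisfy $\e/C\leq|\tau_e|\leq C\e$. Here $C$ is independent of $\e$.
\end{lem}

\begin{proof}
By the Steinitz lemma \cite{GrS}, vectors of length at most $1$ in $\BR^3$ with zero sum can be ordered so that all partial sums have length at most $3$. So we may assume that $S_j=F_1+\dots+F_j$ is $O(\e)$ for every $j$.

The vertices are $o$, the points $p_j=(2+(-1)^j)a_j$ for $1\leq j\leq m$, and triples of points $T_0,\dots,T_m$ in the unit ball. We choose the points of the triples one at a time. Each point of $T_j$ is taken at distance at least $c$ from all points, lines and planes spanned by $o$, $p_{j-1}$, $p_j$, $p_{j+1}$ and the points of $T_{j-2}\cup T_{j-1}\cup T_j$ chosen before. A volume comparison shows that this is possible with an absolute constant $c>0$.

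Let $K_j$ be the complete graph on $T_{j-1}\cup T_j\cup\{p_j\}$. Our graph is the union of $K_1,\dots,K_m$ and the edges $op_j$. The bounds on the degrees and on the angles follow from the choice of the points, since $o$, $p_j$, $p_{j+1}$ are at mutual distance at least $1$. Also, any four vertices of $K_j$ span a tetrahedron whose volume is bounded below. Consecutive graphs $K_j$ share a nondegenerate triangle, so their union is infinitesimally rigid. It remains so after adding $o$, because the $a_j$ span $\BR^3$.

Give the edge $op_j$ the weight $\tau_j$. It contributes $-F_j$ at $p_j$, and this force has zero moment about the origin. Choose a system $G_j$ of forces of size $O(\e)$ on $T_j$, with sum $S_j$ and zero moment, and with $G_0=G_m=0$. The system formed by $F_j$ at $p_j$, by $G_{j-1}$ and by $-G_j$ has zero sum and zero moment. So it is produced by weights of size $O(\e)$ on $K_j$. Adding these weights over $j$, we get a balanced framework.

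It remains to bound the weights from below. Five vertices of $K_j$ satisfy an affine relation $\sum c_v=0$, $\sum c_vp_v=0$, in which all $|c_v|$ are comparable to $1$. The weights $c_vc_{v'}\ell_{vv'}$ on the edges between them are balanced. So, on the space of balanced weights on $K_j$, the value on any given edge is a linear functional whose norm is bounded below. By another volume comparison, we can add balanced weights of size at most $\e$ on $K_j$, so that all its $21$ edges satisfy $|\tau_e|\geq\e/C$. We do this for $j=1,\dots,m$ in turn.
\end{proof}

Call this framework $(p^0,\tau^0)$. From now on $p_o=0$ is fixed. For $p=(p_v)_{v\neq o}$, $\tau=(\tau_e)$ and $\lambda\in\BR^3$, define
$$\Phi(p,\tau,\lambda)=\Bigg(\Big(\frac{\ell_e}{\Pi(\tau_e)}\Big)_e,\ \ \Big(\sum_{e\ni v}\tau_ea_{v,e}-\lambda\times p_v^0\Big)_{v\neq o},\ \ \sum_vp_v^0\times p_v\Bigg).$$
The first component counts the Delaunay periods along each edge. The variable $\lambda$ and the last component take care of the rotations about $o$. The domain and the target of $\Phi$ have the same dimension.

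\begin{lem}\label{nondeg}
There are numbers $t$ arbitrarily close to $1$ such that $D\Phi$ is invertible at $(p^0,t\tau^0,0)$.
\end{lem}

\begin{proof}
The determinant is real analytic in $t\in(0,2)$. So it suffices to show that it is nonzero for small $t$. Let $\mathcal{R}$ be the differential of $p\mapsto(\ell_e)$ at $p^0$. Its kernel consists of the rotations $(\lambda\times p^0_v)_v$, and $(\mathcal{R}^T\tau)_v=-\sum_{e\ni v}\tau_ea_{v,e}$.

Divide the variations of $\tau$ and $\lambda$ by $\log(1/t)$, and multiply the second component of $D\Phi$ by $\log(1/t)$. By \eqref{period}, as $t\to0$, the resulting linear map converges to
$$(\dot p,\dot\tau,\dot\lambda)\mapsto\Big(\tfrac12\big(\mathcal{R}\dot p-(\ell_e\dot\tau_e)_e\big),\ \ -\mathcal{R}^T\dot\tau-(\dot\lambda\times p_v^0)_v,\ \ \sum p_v^0\times\dot p_v\Big).$$
Suppose that this vanishes. Pairing the second component with $(\dot\lambda\times p_v^0)_v$ gives $\dot\lambda=0$. Pairing it with $\dot p$ then gives $\sum\ell_e\dot\tau_e^2=0$. So $\dot\tau=0$, and $\dot p$ is a rotation. By the last component, $\dot p=0$. Hence the limit is invertible.
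\end{proof}

\subsection{The compact surface}

\begin{thm}\label{main}
Let $\Gamma\in\U_1$, let $I\subset\Gamma$ be an open arc, and let $\mathcal{N}$ be a neighborhood of $\Gamma$. Then there are $1$-surfaces of arbitrarily large genus whose boundaries lie in $\mathcal{N}$ and agree with $\Gamma$ outside $I$.
\end{thm}

\begin{proof}
Take $B$, and take $\delta$ from Lemma \ref{flex}. Choose $t$ in Lemma \ref{nondeg} with $|t\tau_i-\tau_i|<\delta/2$. We rename $t\tau^0$ as $\tau^0$, and $tF_i$ as $F_i$. The relations \eqref{balance} still hold, and $\Phi$ is a diffeomorphism near $\pi^0=(p^0,\tau^0,0)$. Let $L$ be large, and let $n_e$ be an integer nearest to $L\ell_e(p^0)/\Pi(\tau^0_e)$. We will place a unit sphere at $Lp_v$ for each $v\neq o$, and use $n_e$ Delaunay periods along the edge $e$. Below, $o(1)$ refers to $L\to\infty$, and it is uniform in all unknowns.

\step{Step 1 - The unknowns:} We use the following variables.
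\begin{itemize}
\item A point $\pi=(p,\tau,\lambda)$ with $|\pi-\pi^0|\leq\delta_1$, and a vector $\xi\in\BR^3$ with $|\xi|\leq\delta_2$.
\item For each $v\neq o$, an element of the set $\K$ of Section \ref{nodes}, for the directions $a_{v,e}(p^0)$.
\item For each $v\neq o$ and each $e\ni v$, a vector $y_{v,e}$ with $|y_{v,e}|\leq2$.
\item For each $v$ and each $e\ni v$, a forcing term $g_{v,e}$ with $\|g_{v,e}\|_{0,\alpha;1.3}\leq1/L$.
\end{itemize}
They range over a compact convex set. We choose $\delta_2$ small, then $\delta_1$ much smaller, and then $L$ large.

For the $i$-th edge $e$ at $o$, put $y_{o,e}=Y_i+\xi\times F_i$. For every edge $e=vv'$, put $Y_{v,e}=Lp_v+y_{v,e}$. Let $\wt a_{v,e}$ be the unit vector from $Y_{v,e}$ to $Y_{v',e}$. Then $\wt a_{v,e}=a_{v,e}(p)+o(1)$.

At $o$, we apply Lemma \ref{flex} to the data $(\tau_e,\wt a_{o,e},Y_{o,e},g_{o,e})$. At $v\neq o$, we apply Section \ref{nodes} to the data $(\tau_e,\wt a_{v,e},g_{v,e})$, and we translate the result by $Lp_v$. In this way each pair $(v,e)$ gets an end, which is the graph of a function $w_{v,e}$. We have $M(w_{v,e})=g_{v,e}$ and $\|w_{v,e}\|_{2,\alpha;1.2}\leq C$ for $s\geq9$.

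By \eqref{flux} and \eqref{endflux}, the force of the curve $s=10$ on this end is $2\pi\wt F_{v,e}$, where
$$\wt F_{v,e}=\tau_e\wt a_{v,e}+o(1).$$
Let $2\pi\wt M$ be the sum of the torques of the curves $s=10$ on the ends at $o$. By \eqref{balance},
\begin{equation}\label{torque}
\wt M=-\mathcal{I}\xi+O(\delta_1)+o(1),\qquad\mbox{where }\ \mathcal{I}\xi=\sum F_i\times(\xi\times F_i).
\end{equation}
The operator $\mathcal{I}$ is positive definite, because the $F_i$ span $\BR^3$.

\step{Step 2 - Joining two ends:} Fix an edge $e$. Its two Delaunay ends have the same weight and opposite directions. Translate them so that they point towards each other, with their first necks $n_e$ periods apart. They then lie on a single Delaunay surface. Their coordinates satisfy $s_1+s_2=S$, where $S\geq L/C$ depends continuously on $\tau_e$.

Let $w_1,w_2$ be the two graph functions, and let $g_1,g_2$ be the two forcing terms. Choose cutoff functions $\chi_j$ with $\chi_j=1$ for $s_j\leq3S/4$ and $\chi_j=0$ for $s_j\geq3S/4+1$. Choose $\beta_1+\beta_2=1$ with $\beta_j=0$ for $s_j\geq S/2+1$. All these functions have fixed profiles. Define
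$$\Psi=M(\chi_1w_1+\chi_2w_2)-\chi_1M(w_1)-\chi_2M(w_2),\qquad g_j'=-\beta_j\Psi .$$
The function $\Psi$ vanishes unless both $s_1$ and $s_2$ are at least $S/4-1$. Where $\chi_1=\chi_2=1$, it equals $M(w_1+w_2)-M(w_1)-M(w_2)$. So its local $C^{0,\alpha}$ norm there is at most $C|w_1|_{2,\alpha}|w_2|_{2,\alpha}\leq Ce^{-1.2S}$. Where $\chi_2$ varies, this norm is at most $C|w_2|_{2,\alpha}\leq Ce^{-0.9S}$, and there $s_1\leq S/4$. Therefore
$$\|g_1'\|_{0,\alpha;1.3}\leq C\big(e^{0.65S-1.2S}+e^{0.325S-0.9S}\big)\leq1/L ,$$
and the same holds for $g_2'$. Notice that if $g_j=g_j'$ for $j=1,2$, then
\begin{equation}\label{rod}
M(\chi_1w_1+\chi_2w_2)=\Psi+g_1+g_2=0 .
\end{equation}

\step{Step 3 - A fixed point:} Define
$$\wt\Phi=\Bigg(\Big(\frac{|Y_{v',e}-Y_{v,e}|}{L\,\Pi(\tau_e)}-\frac{n_e}{L}\Big)_e,\ \ \Big(\sum_{e\ni v}\wt F_{v,e}-\lambda\times p_v^0\Big)_{v\neq o},\ \ \sum_vp_v^0\times p_v\Bigg).$$
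By Step 1, $\wt\Phi=\Phi(\pi)-\Phi(\pi^0)+o(1)$. We update the unknowns as follows. Put
$$\pi'=\Phi^{-1}\big(\Phi(\pi)-\wt\Phi\big),\qquad \xi'=\xi+\mathcal{I}^{-1}\wt M .$$
Apply the node map at each $v\neq o$. Let $y'_{v,e}$ be the center of the first neck of the corresponding Delaunay end, relative to $Lp_v$. Replace the forcing terms by those of Step 2.

We have $\pi'=\pi^0+o(1)$, and $|\xi'|\leq\delta_2$ by \eqref{torque}. The other variables stay in their ranges by Section \ref{nodes} and Step 2. So we have a continuous self-map of a compact convex set, and it has a fixed point.

At the fixed point, $\wt\Phi=0$ and $\wt M=0$. By Lemma \ref{selfmap}, each sphere joins with its ends. The first necks are centered at the points $Y_{v,e}$, and $Y_{v',e}-Y_{v,e}=n_e\Pi(\tau_e)\wt a_{v,e}$. So the two Delaunay ends of each edge already lie on a single Delaunay surface. We replace the two graphs by the graph of $\chi_1w_1+\chi_2w_2$.

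This gives a compact, connected, oriented immersed surface $\mathcal{S}$. Its boundary $\Gamma'$ lies in $\mathcal{N}$ and agrees with $\Gamma$ outside $I$. By \eqref{rod}, it has $h=1$, except that $2(h-1)=k_v$ on the sphere at $v$, for some $k_v$ in the corresponding space $W$.

\step{Step 4 - The functions $k_v$ vanish:} Apply \eqref{flux} to the sphere at $v$, with its ends cut off at $s=10$. We get
$$\int k_vN=2\pi\sum_{e\ni v}\wt F_{v,e}=2\pi\,\lambda\times p_v^0 .$$
On the round sphere, $k\mapsto\int kN$ is an isomorphism from $W$ to $\BR^3$. By \eqref{ubound}, our surface is $C^1$-close to the round sphere on the support of $k_v$. Hence $|k_v|\leq C|\lambda|$, with $C$ independent of $L$.

Next apply \eqref{flux} to the piece at $o$. As $\wt M=0$, the torque of $\Gamma'$ is zero. Finally, apply \eqref{flux} to all of $\mathcal{S}$, with $Z(x)=\lambda\times x$. Since $x=Lp_v+O(1)$ on the support of $k_v$, we get
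$$0=\sum_v\int k_v\langle\lambda\times x,N\rangle=2\pi L\sum_v\langle\lambda\times p_v,\lambda\times p^0_v\rangle+O(|\lambda|^2).$$
For small $\delta_1$, the last sum is at least $|\lambda|^2/C$. So $\lambda=0$ when $L$ is large. Then every $k_v$ vanishes, and $h=1$ on all of $\mathcal{S}$.

By elliptic regularity, $\mathcal{S}$ is smooth up to its boundary. Its genus is the first Betti number of the graph, which is at least $m-1$. This tends to infinity as $\e\to0$.
\end{proof}

\subsection{Generic curves and the Rellich conjecture}\label{conseq}

We now return to arbitrary $H>0$.

\begin{proof}[Proof of Theorem \ref{main1}]
The condition \eqref{heinz} is necessary by \eqref{flux}, and it is preserved under limits. Conversely, suppose that $\Gamma$ satisfies \eqref{heinz}. If some $Z\neq0$ is everywhere tangent to $\Gamma$, then $\Gamma$ is a round circle. Its radius is at most $1/H$ by \eqref{heinz}, so it bounds a spherical cap. Otherwise, the right hand side of \eqref{heinz} is positive for all $Z\neq0$. Then $\Gamma\in\U_{tH}$, that is, $t\Gamma\in\U_H$, for every $t\in(0,1)$. Now Theorem \ref{main} gives the first statement.

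For the second statement, fix $g$ and a nonempty open subset of $\U_H$. By Theorem \ref{main}, this subset contains the boundary of an $H$-surface $\mathcal{S}$ of genus at least $g$. Let $\mathcal{S}_t$ be obtained by removing a boundary collar of width $t$. The Dirichlet eigenvalues of the Jacobi operator on $\mathcal{S}_t$ are continuous and strictly increasing in $t$. So none of them is zero for small $t>0$. By the implicit function theorem, every curve close to $\partial\mathcal{S}_t$ bounds an $H$-surface diffeomorphic to $\mathcal{S}$. The union of all the neighborhoods obtained in this way is the required open dense set $\mathcal{O}_{H,g}\subset\U_H$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{generic}]
The union of $\mathcal{O}_{H,g}$ with the complement of $\overline{\U_H}$ is open and dense in the space of all Jordan curves. Let $\Gamma$ be a noncircular curve which lies in these sets for all rational $H>0$ and all $g$. If $H<H^*(\Gamma)$ is rational, then $\Gamma\in\U_H$, and hence $\Gamma\in\mathcal{O}_{H,g}$ for every $g$. As $\mathcal{O}_{H,1}$ is open, it contains $t\Gamma$ for all $t$ close to $1$. So $\Gamma$ bounds a $tH$-surface for all such $t$.
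\end{proof}

\subsection{Planar curves}

For a planar curve of length $|\Gamma|$ which encloses a region $\Omega$, Heinz's bound reads $H\leq|\Gamma|/(2|\Omega|)$. The next result applies to every centrally symmetric planar Jordan curve, and in particular to every ellipse.

\begin{cor}
Let $\Gamma$ be a planar Jordan curve whose centroid coincides with that of $\Omega$. Then $\Gamma$ is a limit of planar curves which bound $H$-surfaces if and only if $H\leq|\Gamma|/(2|\Omega|)$.
\end{cor}

\begin{proof}
Let $e_3$ be the unit normal of the plane. For $Z\in\kk$, the function $\langle Z,e_3\rangle$ is affine. So
$$\Big|\int_\Gamma\omega_Z\Big|=\Big|\int_\Omega\langle Z,e_3\rangle\Big|=\frac{|\Omega|}{|\Gamma|}\Big|\int_\Gamma\langle Z,e_3\rangle\Big|\leq\frac{|\Omega|}{|\Gamma|}\int_\Gamma|Z\times T| ,$$
with equality for $Z=e_3$. Hence $H^*(\Gamma)=|\Gamma|/(2|\Omega|)$.

It remains to keep the perturbed curve in the plane. Since $\Fl(\Gamma)=0$ on $B$, we have $\int_\Gamma\langle e_3,\nu\rangle\neq0$. So $B$ is transverse to the plane along some arc $I$. In Lemma \ref{flex}, we use this arc, and we choose the transverse field to be parallel to the plane along it.
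\end{proof}

\section{Concluding Remarks}\label{remarks}

\subsection{Individual curves}

We have not proved that every $\Gamma\in\U_H$ bounds an $H$-surface. The surface $B$ of Theorem \ref{open} has exactly the boundary $\Gamma$. The curve moves only in Lemma \ref{flex}, and only within a finite dimensional family. To keep it fixed by the present method, one would need a nondegeneracy property of $B$ under Dirichlet boundary conditions. It is natural to expect that the theorem holds for all curves in $\U_H$.

\subsection{Disks and embedded surfaces}

Our surfaces have large genus, and they intersect themselves because they contain pieces of nodoids. Restricting the topology can change the answer drastically. For example, the only immersed $H$-disks bounded by a round circle are the spherical caps \cite{Es, MN}, while the same circle can bound infinitely many $H$-surfaces of higher genus \cite{K2}. Theorem \ref{main1} shows that any nonexistence theorem which goes beyond \eqref{heinz}, and which applies to an open set of curves, must use a further hypothesis on the surface, such as embeddedness, stability, or a bound on its genus or area.

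\end{document}
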